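\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ci}{C^\infty}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}

\begin{document}

\title[Anosov actions and time-changed rank one factors]
{Anosov $\Z^k$ actions on arbitrary manifolds and time-changed rank one factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $\Ci$ action of $\Z^k$ with one transitive Anosov element, on any compact manifold, is $\Ci$-conjugate to an affine action on an infranilmanifold unless it has a measurable rank one factor of positive entropy after a time change. Nothing is assumed about Lyapunov exponents, Jordan blocks, invariant volume or rates of mixing.
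\end{abstract}

\maketitle

\section{Introduction}

A single Anosov diffeomorphism has many smooth deformations, while a higher rank abelian group containing one tends to have none. Katok and Spatzier proved this for perturbations of algebraic actions \cite{KS97}. The corresponding global statement is their well-known conjecture, see \cite{Sp,V} for its history.

\medskip
{\sl Classification Conjecture: A transitive $\Ci$ Anosov action of $\Z^k$ or $\R^k$ without rank one factors is, up to finite covers, $\Ci$-conjugate to an algebraic action.}
\medskip

For $\Z^k$ the models are affine actions on infranilmanifolds. If the manifold is known to be an infranilmanifold, the theorems of Franks and Manning \cite{Fr,M} give a bi-H\"older conjugacy to an affine action, the \emph{linearization}, and the problem is to prove that it is smooth. Rodriguez Hertz did so on tori under rank or bunching conditions \cite{RH}. Fisher, Kalinin and Spatzier \cite{FKS1} avoided all pinching at the price of three assumptions: the linearization is semisimple; it is totally non-symplectic (TNS), meaning that no two Lyapunov exponents are negatively proportional; and every Weyl chamber contains an Anosov element. They removed the first two assumptions in \cite{FKS2}, and Rodriguez Hertz and Wang removed the third \cite{RHW}. What remains is only the absence of rank one factors.

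On an arbitrary manifold there is no linearization to start from. Classification is known for totally Cartan actions \cite{KaSp,SV}, for TNS actions with quasiconformality or pinching and with non-resonance or integrability conditions \cite{KaSa1,KaSa2,DX}, and for certain actions with invariant conformal structures \cite{DSVX}. These results require many Anosov elements and restrict the derivative along the coarse Lyapunov foliations. Moreover, Vinhage \cite{V} disproved the conjecture for $\R^2$ by showing that a time change can destroy the rank one factors of a product; see also \cite{MS}. It is therefore natural to use a notion of factor that allows time changes. We prove the conjecture for $\Z^k$ with such a notion.

Throughout, $\alpha$ is a $\Ci$ action of $\Z^k$, $k\ge2$, on a compact connected manifold $M$, and $f=\alpha(a)$ is a transitive Anosov diffeomorphism. An \emph{invariant Gibbs measure} is an equilibrium state of $f$, for a H\"older potential, that is preserved by the whole action. Examples are the measure of maximal entropy, the SRB measure, and an invariant volume if there is one. Let $S$ be the shift on $\{0,1\}^\Z$, $(Sw)_i=w_{i-1}$.

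\begin{definition}\label{def}
A \emph{time-changed rank one factor} of $(\alpha,\mu)$ consists of
\begin{enumerate}
\item[(i)] an ergodic $\Z^k$ action on a Lebesgue space $(X,\nu)$ which extends $(\alpha,\mu)$ without adding entropy: $h_\nu(a)=h_\mu(a)$;
\item[(ii)] a measurable cocycle $\tau:\Z^k\times X\to\Z$ such that each $\tau(t,\cdot)$ is bounded and $\int\tau(a,\cdot)\,d\nu\ne0$;
\item[(iii)] a measurable map $\Psi:X\to\{0,1\}^\Z$ with $\Psi(tz)=S^{\tau(t,z)}\Psi(z)$ which has positive entropy:
$\limsup_n \frac1n H_\nu(\Psi_{-n},\dots,\Psi_n)>0$.
\end{enumerate}
\end{definition}

If $X=M$ and $\tau$ is a homomorphism, this is an ordinary measurable rank one factor of positive entropy. A general $\tau$ lets the speed along the orbits of $S$ vary. The extension in (i) absorbs finite covers, finite index subgroups, and the rounding of real times to integers.

\begin{theorem}\label{main}
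Let $\alpha$ be a $\Ci$ action of $\Z^k$ on a compact connected manifold with a transitive Anosov element. The following are equivalent.
\begin{enumerate}
\item $\alpha$ is $\Ci$-conjugate to an affine action on an infranilmanifold without algebraic rank one factors.
\item No invariant Gibbs measure has a time-changed rank one factor.
\item $\alpha$ preserves a volume, and this volume has no time-changed rank one factor.
\end{enumerate}
\end{theorem}

Thus every such action is either affine or has a time-changed rank one factor. Each of the four hypotheses of \cite{FKS1}, including the one on the manifold, is gone. They are replaced by a qualitative condition which is necessary as well as sufficient. The condition on the volume in (3) involves only the measure-preserving action, so we obtain the following.

\begin{corollary}\label{iso}
Suppose that $\alpha$ preserves a volume $\mu$. Let $\rho$ be an affine action without algebraic rank one factors such that $\rho(a)$ is hyperbolic. If $(\alpha,\mu)$ is measurably isomorphic to $\rho$ with Haar measure, then $\alpha$ is $\Ci$-conjugate to an affine action on an infranilmanifold.
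\end{corollary}

Condition (2) is invariant under bi-H\"older conjugacy. Hence we also recover the main theorems of \cite{FKS1,FKS2,RHW}, by a different proof.

\begin{corollary}\label{nil}
An Anosov $\Z^k$ action on an infranilmanifold is $\Ci$-conjugate to its linearization if the latter has no algebraic rank one factor, in particular if it is TNS.
\end{corollary}

Theorem \ref{main} falls short of the literal conjecture: the factor it produces is measurable, lives on an extension, and involves a time change. The next result shows that the time change cannot be removed without solving a problem about a single Anosov diffeomorphism.

\begin{proposition}\label{obstruction}
Suppose that some transitive $\Ci$ Anosov diffeomorphism of a compact connected manifold $M_0$ fixes a nonzero class in $H^1(M_0;\Z)$. Then there is a $\Ci$ action of $\Z^2$ with a transitive Anosov element which has no continuous rank one factor and is not smoothly conjugate to an affine action.
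\end{proposition}

Hirsch \cite{H} excluded such classes under finiteness assumptions on the homology of covering spaces. We know of no proof in general. The actions in Proposition \ref{obstruction} are not totally Anosov, and for totally Anosov actions we leave the literal conjecture open.

We briefly describe the proof. As in \cite{FKS1}, we use measurable normal forms along leaves. We do not use Weyl chamber walls or holonomies, however. We regard the magnification of one normal form coordinate as a time change, an idea related to the synchronizing time changes of \cite{KKRH}. A geometric object on a line of this coordinate, viewed at all scales, gives a map $\Psi$ as in Definition \ref{def}. If $\Psi$ has zero entropy, the object looks the same from all points of the line. This makes invariant sections of vector bundles smooth along almost every stable and unstable leaf. A compactness argument then makes them smooth on $M$. As in \cite{KaSa1,DX}, we finish with the theorem of Benoist and Labourie \cite{BL}. Section \ref{outline} gives more details.

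\section{Preliminaries}\label{prelim}

A \emph{volume} is a probability measure with positive $\Ci$ density. We write $tx$ for $\alpha(t)x$, and we also denote by $f$ the action of $a$ on extensions. A statement depending on $n$, and possibly on $j\in[0,n]$, holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$, uniformly in $j$.

\subsection{Gibbs measures and unstable plaques}\label{gibbs}
The following facts are standard, see \cite{B}. Gibbs measures are ergodic. Two H\"older potentials have the same equilibrium state exactly when their difference is H\"older cohomologous to a constant. Let $J$ and $J^u$ be the full and the unstable Jacobian of $f$. The potential $-\log J^u$ has zero pressure. Its equilibrium state, the SRB measure, is the only invariant measure with absolutely continuous conditional measures on unstable leaves. If $\log J$ is cohomologous to a constant, then $f$ preserves a volume \cite{LMM}, which is the SRB measure.

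By the chain rule, composing $\log J$ or $\log J^u$ with an element of the action changes it by a coboundary. So the equilibrium states of linear combinations of these two functions are $\alpha$-invariant.

Fix a Markov partition $P$ of small diameter and an invariant Gibbs measure $\mu$. Then $\mu(\partial P)=0$. We identify finite partitions with finite-valued functions. Let $\G_j$ be the $\sigma$-algebra generated by $P\circ f^i$, $i\le j$. The $\G_j$ increase to the full $\sigma$-algebra, and $h_\mu(f)=H(P\circ f\mid\G_0)$. The atoms of $\G_0$ are \emph{plaques} $\xi(x)\subset W^u(x)$. Almost every $x$ is interior to its plaque in the leaf topology, and the sets $f^j\xi(f^{-j}x)$ eventually cover any compact subset of $W^u(x)$.

The conditional measures on these sets define a Radon measure $\mu^u_x$ on $W^u(x)$, up to a scalar. The map $\alpha(t)$ takes $\mu^u_x$ to a multiple of $\mu^u_{tx}$.

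\subsection{Normal forms}
Let $\lambda_1\ge\dots\ge\lambda_d>0$, and give the coordinate $y_l$ on $\R^d$ the weight $\lambda_l$. Let $SR$ be the group of polynomial diffeomorphisms of $\R^d$ whose $l$-th component has weighted degree at most $\lambda_l$ for each $l$. This component is linear in the variables of weight $\lambda_l$, plus a polynomial in the variables of smaller weight. The group $SR$ preserves the space of polynomials of weighted degree at most $D$, for every $D$.

\begin{theorem}[{\cite[Theorem 2.5 and Corollary 2.4]{KaSa3}, see also \cite{Me}}]\label{nf}
Let $F$ be a $\Ci$ diffeomorphism of a compact manifold preserving an ergodic measure whose positive Lyapunov exponents, with multiplicity, are $\lambda_1\ge\dots\ge\lambda_d$. Then almost every unstable manifold carries an atlas of global $\Ci$ charts onto $\R^d$ with transition maps in $SR$. A chart can be chosen measurably at almost every point so that its derivative there takes the Oseledets spaces to the coordinate spaces of the same weight. Every $\Ci$ diffeomorphism that commutes with $F$ and preserves the measure is given in these charts by elements of $SR$, on almost every leaf.
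\end{theorem}

\subsection{Affine actions}\label{affine}
A topological conjugacy between hyperbolic affine maps of nilmanifolds is affine \cite{W}. By lifting to nilmanifold covers, the same holds on infranilmanifolds. In particular the centralizer of such a map consists of affine maps.

Consider an affine action in which $a$ is hyperbolic. A finite index subgroup $\Lambda$ lifts to an action by automorphisms of a nilmanifold cover $\tilde M$. The action has an \emph{algebraic rank one factor} if $\Lambda$ can be chosen to act on a nontrivial quotient torus of $\tilde M$ through the powers $B^{\tau(t)}$ of one automorphism $B$. In that case Haar measure has a time-changed rank one factor. Indeed, let $X=\Z^k\times_\Lambda\tilde M$ be the induced action, take the cocycle induced by the homomorphism $\tau$, and code $B$ by a two-set partition of positive entropy.

Suppose there is no algebraic rank one factor. For each joint eigenvalue $\zeta$ of $\Lambda$ on the maximal torus quotient, the subgroup on which $\zeta$ is a root of unity has corank at least two, see \cite{St} and \cite[\S2.5]{RHW}. These subgroups contain no nonzero multiple of $a$. So for $b\in\Lambda$ outside finitely many proper subspaces, $b$ and a multiple of $a$ generate a copy of $\Z^2$ whose nontrivial elements are all ergodic on $\tilde M$. By \cite[Theorem 1.1]{GS}, this $\Z^2$ action is exponentially mixing for H\"older functions with respect to Haar measure.

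\subsection{An entropy lemma}
For a finite partition $q$ and $\sigma$-algebras $\HH,\HH'$ we write
$I(q;\HH'\mid\HH)=H(q\mid\HH)-H(q\mid\HH\vee\HH')$.
The next lemma is a quantitative form of the classical argument of Rokhlin and Sinai for the Pinsker algebra.

\begin{lemma}\label{entropy}
Let $f$ be an invertible measure-preserving map, and let $\HH_0$ be a $\sigma$-algebra such that $\HH_j=f^{-j}\HH_0$ increases with $j$. Let $q$ and $\A_n$ be finite partitions with
\[
\limsup_n \frac{H(\A_n)}n\le\kappa,\qquad
\max_{0\le j\le n}H(q\circ f^j\mid\HH_j\vee\A_n)\to0 .
\]
Then $I(q;\HH_L\mid\HH_0)\le\kappa L$ for all $L\ge1$. If $\kappa$ can be taken arbitrarily small, then $q$ is conditionally independent of $\bigvee_j\HH_j$ given $\HH_0$.
\end{lemma}

\begin{proof}
By invariance and the chain rule, for $0\le j<n$,
\begin{align*}
I(q;\HH_L\mid\HH_0)&=I(q\circ f^j;\HH_{j+L}\mid\HH_j)\\
&\le H(\A_n\mid\HH_j)-H(\A_n\mid\HH_{j+L})+H(q\circ f^j\mid\HH_j\vee\A_n).
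\end{align*}
Summed over $j<n$, the differences telescope to at most $LH(\A_n)$. Divide by $n$ and let $n\to\infty$.
\end{proof}

By Fano's inequality, the second hypothesis holds if $\HH_j\vee\A_n$ determines $q\circ f^j$ with high probability. This is the case when $q$ records the position of a random point $v$ in a partition with null boundaries, and $\HH_j\vee\A_n$ determines $v\circ f^j$ up to an error that tends to zero, with high probability.

\section{Outline of the proof of Theorem \ref{main}}\label{outline}

In Section \ref{charts} we fix an invariant Gibbs measure and pass to an extension $X$ whose fibers are compact spaces of flags. It adds no entropy. On $X$ the action along unstable leaves is triangular, and it multiplies the coordinate $y_l$ by $e^{\tau_l}$ for an integer cocycle $\tau_l$. This deals with Jordan blocks and rotations at once.

The absence of time-changed rank one factors is used only in Section \ref{invariance}, and only for the cocycles $\tau_l$. There we show that any measurable object which is rescaled by $e^{\tau_l}$ under the action is constant on plaques.

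We apply this twice. In Section \ref{volume} the object is the conditional measure on a $y_l$-line, which turns out to be Lebesgue or a point mass. For Gibbs measures close to the SRB measure, entropy excludes point masses. This yields an invariant volume and proves (2)$\Rightarrow$(3). In Section \ref{leaves} the object is a finite-dimensional space of functions on the line, which turns out to consist of polynomials. An induction over the coordinates shows that measurable invariant sections of vector bundles are smooth along almost every leaf.

The resulting bounds are not uniform. In Section \ref{limit} we make them uniform by a limiting argument that uses $f$ alone. Then the Oseledets splitting is smooth, there is a smooth invariant connection, and (3)$\Rightarrow$(1) follows. Section \ref{examples} contains (1)$\Rightarrow$(2), the corollaries, and Proposition \ref{obstruction}.

\section{Triangular charts}\label{charts}

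Fix an invariant Gibbs measure $\mu$, with positive exponents $\lambda_1\ge\dots\ge\lambda_d$ for $f$. By Theorem \ref{nf} and measurable selection, choose normal form charts $Z_x:W^u(x)\to\R^d$ that depend only on the plaque $\xi(x)$. Let $G$ be the group of invertible block diagonal matrices with one block for each distinct exponent. Let $A(t,x)\in G$ be the block diagonal part of $Z_{tx}\circ\alpha(t)\circ Z_x^{-1}\in SR$.

Then $A$ is a cocycle, and $A(ja,\cdot)$ is $\G_j$-measurable for $j\ge0$. Each block is measurably cohomologous to the derivative on the corresponding Oseledets space. Hence for every $\e>0$, with high probability,
\begin{equation}\label{sv}
\text{the block of $A(ja,x)$ with exponent $\lambda$ has singular values in }
[e^{j\lambda-\e n},e^{j\lambda+\e n}].
\end{equation}

Let $B<G$ consist of the upper triangular matrices with diagonal entries in $e^\Z$. Then $G/B$ is a compact manifold. Orthogonal and blockwise scalar matrices act on it through a compact group. By the polar decomposition, a matrix whose blocks have condition number at most $e^s$ therefore acts with Lipschitz constant at most $e^{C(1+s)}$.

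Put $X=M\times G/B$, with the action $t(x,\omega)=(tx,A(t,x)\omega)$. The probability measures on $X$ projecting to $\mu$ form a compact convex set on which $\Z^k$ acts continuously. So there is an ergodic invariant measure $\nu$ among them. We write $z=(x,\omega)$ and regard the $\G_j$ as $\sigma$-algebras on $X$.

\begin{lemma}\label{extension}
We have $h_\nu(f)=h_\mu(f)$, and $\omega$ is conditionally independent of $x$ given $\G_0$.
\end{lemma}

The second assertion is a form of Ledrappier's invariance principle \cite{L}.

\begin{proof}
Let $q$ record the position of $\omega$ in a finite partition of $G/B$ with null boundaries. Let $\A_n$ record $\omega$ with precision $e^{-\e n}$, so that $H(\A_n)\le\e n\dim G/B+O(1)$. By \eqref{sv}, with high probability $A(ja,x)$ has Lipschitz constant at most $e^{\e n/2}$ on $G/B$. So $\G_j\vee\A_n$ determines the second coordinate of $f^jz$ up to $e^{-\e n/2}$. Since $\e$ is arbitrary, Lemma \ref{entropy} shows that $q$ is conditionally independent of $x$ given $\G_0$.

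The same estimates show that $H(\bigvee_{j<n}q\circ f^j\mid x)=o(n)$. By Pinsker's formula, $h_\nu(f,q\vee P)=h_\mu(f)$. Both assertions follow by letting $q$ get finer.
\end{proof}

Let $\F_j$ be generated by $\G_j$ and $\omega$, for $j\ge0$. Since $A(ja,\cdot)$ is $\G_j$-measurable, $\F_j=f^{-j}\F_0$. These $\sigma$-algebras increase to the full one.

Choose a bounded Borel section $s:G/B\to G$, and define the $\F_0$-measurable charts $Y_z=s(\omega)^{-1}Z_x$. The maps
\[
T(t,z)=Y_{tz}\circ\alpha(t)\circ Y_z^{-1}\in SR
\]
have their block diagonal part in $B$. Thus the $l$-th component of $T(t,z)$ is
\begin{equation}\label{tri}
e^{\tau_l(t,z)}y_l+p_l(y_{l+1},\dots,y_d),
\end{equation}
where $p_l$ is a polynomial depending on $(t,z)$ and $\tau_l$ is an integer cocycle. The map $T(ja,z)$ is $\F_j$-measurable for $j\ge0$.

Put $y(z)=Y_z(x)$, so that $y(tz)=T(t,z)y(z)$. Let $m_z$ be the image of $\mu^u_x$ under $Y_z$. By Lemma \ref{extension}, the law of $y(z)$ given $\F_0$ is the normalized restriction of $m_z$ to $Y_z(\xi(x))$.

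We will evaluate at $y(z)$ identities that hold only $m_z$-almost everywhere and involve $T(t,z)$ and the atom of $tz$. This is legitimate. Up to a null set a leaf is a countable union of plaques, so these data take only countably many values on an atom of $\F_0$.

\begin{lemma}\label{clock}
Fix $l$.
\begin{enumerate}
\item For every $\e>0$, with high probability $|\tau_l(ja,z)-j\lambda_l|\le\e n$.
\item There is a measurable $u:X\to\Z$ such that $\tau_l'(t,z)=\tau_l(t,z)+u(tz)-u(z)$ is bounded for each $t$, and $\int\tau_l'(a,\cdot)\,d\nu=\lambda_l$.
\item If $r:X\to[0,\infty]$ is measurable and $r(fz)=e^{\pm\tau_l(a,z)}r(z)$, with a fixed sign, then $r\in\{0,\infty\}$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal entries of a triangular matrix lie, in absolute value, between its extreme singular values. So (1) follows from \eqref{sv}. Part (3) follows from (1), because $r\circ f^j$ has the same law as $r$.

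For (2), let $\varrho(z)$ be the Riemannian distance in $E^u(x)$ from $\partial/\partial y_l$ to the span of the $\partial/\partial y_i$, $i<l$. Then $e^{\tau_l(t,z)}\varrho(tz)/\varrho(z)$ is the factor by which $D\alpha(t)$ expands a one-dimensional subquotient of $E^u$. It is bounded above and below. Take $u=\lfloor\log\varrho\rfloor$. The value of the mean follows from (1).
\end{proof}

\section{Invariance along unstable leaves}\label{invariance}

\begin{proposition}\label{key}
Suppose that $(\alpha,\mu)$ has no time-changed rank one factor. Let $\Delta$ be an automorphism of a standard Borel space $\Omega$, and let $\Phi:X\to\Omega$ be measurable with
\[
\Phi(tz)=\Delta^{\tau_l(t,z)}\Phi(z)\qquad\text{for all }t\in\Z^k\text{ and almost all }z.
\]
Then $\Phi$ is $\F_0$-measurable.
\end{proposition}

\begin{proof}
It suffices to treat $q=1_E\circ\Phi$ for a Borel set $E\subset\Omega$. With $u$ as in Lemma \ref{clock}, define
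\[
\Psi(z)_i=1_E\big(\Delta^{u(z)-i}\Phi(z)\big).
\]
Then $\Psi(tz)=S^{\tau_l'(t,z)}\Psi(z)$. By Lemmas \ref{extension} and \ref{clock}, $X$ and $\tau'_l$ satisfy (i) and (ii) of Definition \ref{def}. So the hypothesis gives $H(\Psi_{-n},\dots,\Psi_n)=o(n)$.

Let $\A_n$ record the $\Psi_i$ with $|i|\le(\lambda_l+2)n$, and also $u$ when $|u|\le n$. Then $H(\A_n)=o(n)$. We have
\[
q(f^jz)=\Psi(z)_{\,u(z)-\tau_l(ja,z)},
\]
and $\tau_l(ja,\cdot)$ is $\F_j$-measurable. By Lemma \ref{clock}(1), $\F_j\vee\A_n$ determines $q\circ f^j$ with high probability. Lemma \ref{entropy} shows that $q$ is conditionally independent of the full $\sigma$-algebra given $\F_0$. In particular it is conditionally independent of itself, hence $\F_0$-measurable.
\end{proof}

\section{Invariant volume}\label{volume}

The alternative between Lebesgue measure and a point mass in the next proof goes back to Katok and Spatzier \cite{KS96}. The entropy bound is of Ledrappier--Young type \cite{LY}.

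\begin{proposition}\label{gap}
Suppose that the invariant Gibbs measure $\mu$ has no time-changed rank one factor. Then either $\mu$ is the SRB measure, or
\[
h_\mu(f)\le\int\log J^u\,d\mu-\lambda_d .
\]
\end{proposition}

\begin{proof}
For $0\le l\le d$, let $\eta_l$ be generated by $\F_0$ and $y_{l+1}(z),\dots,y_d(z)$. Put $h_l=H(P\circ f\mid\eta_l)$. Then $h_0=0$, because $\eta_0$ is the full $\sigma$-algebra, and $h_d=h_\mu(f)$ by Lemma \ref{extension}. We first show that
\begin{equation}\label{LY}
h_l-h_{l-1}\le\lambda_l .
\end{equation}
By \eqref{tri}, $\HH_j=f^{-j}\eta_l$ equals $\eta_l\vee\F_j$. Hence $h_l-h_{l-1}$ is the supremum of $I(q;\HH_1\mid\HH_0)$, where $q$ records the position of $y_l(z)$ in a finite partition of $\R$ into intervals with null boundaries. Let $\A_n$ record $y_l(z)$ with precision $e^{-n(\lambda_l+2\e)}$ when $|y_l(z)|\le n$. The number $y_l(f^jz)-e^{\tau_l(ja,z)}y_l(z)$ is $\HH_j$-measurable. So with high probability $\HH_j\vee\A_n$ determines $y_l(f^jz)$ up to $e^{-\e n}$. Lemma \ref{entropy} with $\kappa=\lambda_l+2\e$ gives \eqref{LY}.

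Now suppose that almost every $m_z$ is invariant under translations in $y_1,\dots,y_{l-1}$. This is vacuous for $l=1$. Then $m_z$ is the product of Lebesgue measure and a Radon measure $\bar m_z$ in the variables $(y_l,\dots,y_d)$. Let $\Phi(z)$ be the conditional measure of $\bar m_z$ on the $y_l$-line through $(y_l(z),\dots,y_d(z))$, with the origin placed at this point. It is a Radon measure on $\R$, defined up to a scalar. By \eqref{tri}, $\Phi(tz)$ is the dilation of $\Phi(z)$ by $e^{\tau_l(t,z)}$. So $\Phi$ is $\F_0$-measurable by Proposition \ref{key}.

Let $\Gamma(z)$ be the closed group of translations that preserve $\Phi(z)$ up to a scalar. Moving the point along the line translates $\Phi$. Since $\Phi$ is constant on the plaque, and $x$ is interior to it, $\Phi(z)$-almost every number near $0$ lies in $\Gamma(z)$. We have $\Gamma(tz)=e^{\tau_l(t,z)}\Gamma(z)$, so Lemma \ref{clock}(3) shows that $\Gamma(z)$ is not a lattice. By ergodicity there are two cases.

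If $\Gamma(z)=\R$ almost everywhere, then $\Phi(z)=e^{c(z)s}ds$, and Lemma \ref{clock}(3) applied to $|c|$ gives $c=0$. So $m_z$ is also invariant under translations in $y_l$, and we pass to $l+1$.

If $\Gamma(z)=\{0\}$ almost everywhere, then $0$ is isolated in the support of $\Phi(z)$. Its distance to the rest of the support is infinite by Lemma \ref{clock}(3). So $\Phi(z)$ is a point mass, $\eta_{l-1}=\eta_l$, and $h_l=h_{l-1}$. Summing \eqref{LY} over the other indices gives the asserted inequality.

If the second case never occurs, then $m_z$ is Lebesgue measure and $\mu$ is the SRB measure.
\end{proof}

\begin{proof}[Proof of {\rm(2)$\Rightarrow$(3)} in Theorem \ref{main}]
Let $\mu_s$ be the equilibrium state of $-\log J^u+s\log J$. It is an invariant Gibbs measure. Comparing it with $\mu_0$ in the variational principle gives
\[
h_{\mu_s}(f)-\int\log J^u\,d\mu_s\ge-2|s|\,\|\log J\|_\infty .
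\]
The positive exponents of all invariant measures are bounded away from zero. So Proposition \ref{gap} shows that $\mu_s=\mu_0$ for small $s\neq0$. Hence $\log J$ is cohomologous to a constant and $\mu_0$ is a volume. By (2) it has no time-changed rank one factor.
\end{proof}

\section{Smoothness along almost every leaf}\label{leaves}

In this section and the next we assume (3) and let $\mu$ be the invariant volume. Then each $m_z$ is equivalent to Lebesgue measure.

Let $L^0(\R^d)$ be the space of measurable functions modulo null sets, with local convergence in measure. It is Polish, and its finite-dimensional subspaces form a standard Borel space. A \emph{leafwise family} is an $\F_0$-measurable assignment of finite-dimensional subspaces $\V(z)\subset L^0(\R^d)$ such that
\[
\V(z)=\V(tz)\circ T(t,z)\qquad\text{for all }t\in\Z^k\text{ and almost all }z.
\]

\begin{proposition}\label{poly}
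Every leafwise family consists of polynomials, for almost all $z$.
\end{proposition}

\begin{proof}
We prove this for families of functions that depend only on $(y_l,\dots,y_d)$, by descending induction on $l$. For $l=d+1$ the functions are constant. Assume the claim for $l+1$, and let $\V$ be a family of functions of $(y_l,\dots,y_d)$.

We first show that they are polynomial in $y_l$. With $e_l$ the $l$-th basis vector, put
\[
\Phi(z)=\{\,s\mapsto F(y(z)+se_l):F\in\V(z)\,\}\subset L^0(\R).
\]
This is defined almost everywhere by Fubini's theorem. By \eqref{tri}, $\Phi(tz)$ is obtained from $\Phi(z)$ by dilating the variable by $e^{\tau_l(t,z)}$. So $\Phi$ is $\F_0$-measurable by Proposition \ref{key}. Moving the point along the line translates the functions. Hence $\Phi(z)$ is invariant under a set of translations of positive measure, and therefore under all translations.

Translations act on $\Phi(z)$ as a continuous one-parameter linear group, so $\Phi(z)$ consists of exponential polynomials. The spectral radius $r(z)$ of the generator satisfies $r(tz)=e^{-\tau_l(t,z)}r(z)$, and it vanishes by Lemma \ref{clock}(3). Thus $\Phi(z)$ consists of polynomials of degree less than $\dim\V(z)$.

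So every $F\in\V(z)$ is such a polynomial in $y_l$ on almost every line through the interior of the plaque. We apply this at $f^{-j}z$ and use that the sets $f^j\xi(f^{-j}x)$ exhaust the leaf. It follows that $F$ is a polynomial in $y_l$ whose coefficients are measurable functions of $(y_{l+1},\dots,y_d)$.

Let $\partial=\partial/\partial y_l$ and $\V_1(z)=\sum_{i\ge0}\partial^i\V(z)$. For functions of $(y_l,\dots,y_d)$ we have $\partial(F\circ T)=e^{\tau_l}(\partial F)\circ T$. So $\V_1$ is a leafwise family. The largest weighted degree of a polynomial in $\V_1(z)$ is an invariant function, hence a constant $D$; put $D=0$ if there is no nonzero polynomial. Let $\Pi$ be the space of polynomials in $(y_l,\dots,y_d)$ of weighted degree at most $D+\lambda_l$. It is preserved by all $T(t,z)$. Therefore
\[
\V_2(z)=\{F\in\V_1(z)+\Pi:\ \partial F=0\}
\]
is a leafwise family of functions of $(y_{l+1},\dots,y_d)$. By the inductive assumption it consists of polynomials.

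We conclude that every $F\in\V_1(z)$ is a polynomial, by induction on its degree in $y_l$. The function $\partial F\in\V_1(z)$ is zero or has lower degree, so it is a polynomial. Its weighted degree is at most $D$, so $\partial F=\partial p$ for some $p\in\Pi$. Then $F-p\in\V_2(z)$ is a polynomial.
\end{proof}

An \emph{equivariant bundle} is a $\Ci$ vector bundle $V\to M$ with a $\Ci$ action of $\Z^k$ by bundle automorphisms covering $\alpha$.

\begin{proposition}\label{leafwise}
Let $\sigma$ be a measurable $\Z^k$-invariant section of an equivariant bundle $V$. On almost every unstable leaf, and on almost every stable leaf, $\sigma$ agrees almost everywhere with a $\Ci$ section.
\end{proposition}

\begin{proof}
Choose a linear functional $\ell$ on $\R^k$ with $\ell(a)$ large, and multiply the action of $t$ on $V$ by $e^{\ell(t)}$. Then $f$ expands the fibers uniformly. The new action extends to the compact manifold $\mathbb P(V\oplus\R)$ and preserves the copy of $\mu$ on the zero section. The unstable manifold of a point $x$ of the zero section is $V|_{W^u(x)}$.

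Apply Theorem \ref{nf} to this system. Consider the functions on $V|_{W^u(x)}$ which are, in normal form charts, polynomials of weighted degree at most the top exponent. Differentiate them in the fiber direction along the zero section. This gives a finite-dimensional space $\mathcal S(x)$ of $\Ci$ sections of $V^*$ over $W^u(x)$. It depends only on the leaf. It spans $V^*$ at every point of the leaf, since the coordinate functions are included. It is equivariant for the new action, and hence for the original one, because the two differ by scalars.

The spaces $\V(z)=\{\langle\gamma,\sigma\rangle\circ Y_z^{-1}:\gamma\in\mathcal S(x)\}$ form a leafwise family. By Proposition \ref{poly} they consist of polynomials, and the claim for unstable leaves follows. Definition \ref{def} is unchanged when $a$ is replaced by $-a$, so the same proof applies to stable leaves.
\end{proof}

\section{Limiting argument}\label{limit}

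The next proposition concerns only the volume-preserving Anosov diffeomorphism $f$.

\begin{proposition}\label{uniform}
Let $\sigma$ be a measurable $f$-invariant section of an equivariant bundle $V$. Suppose that it agrees almost everywhere with a $\Ci$ section $\sigma^u$ on almost every unstable leaf, and with a $\Ci$ section $\sigma^s$ on almost every stable leaf. Then $\sigma$ agrees almost everywhere with a $\Ci$ section on $M$.
\end{proposition}

\begin{proof}
Choose a metric on $M$ in which $f^{-1}$ contracts unstable leaves by a factor $\theta<1$. Let $\delta$ be small compared with the size of the local product structure, and let $W^u_\delta(x)$ be the closed $\delta$-ball in the leaf. Fix a metric and a connection on $V$, and let $L$ bound the norm of $f$ on the fibers. Using covariant derivatives along the leaves, put
\[
N_i(x)=\sup_{W^u_\delta(x)}|\nabla^i\sigma^u| .
\]
The section $\sigma^u$ is invariant and $W^u_\delta(fx)\subset fW^u_\delta(x)$. So the chain rule gives
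\[
N_i(fx)\le L\theta^iN_i(x)+C_i\big(N_0(x)+\dots+N_{i-1}(x)\big).
\]
Take any $r$ with $L\theta^{r+1}\le1/2$, and put $N=N_0+\dots+N_r$. Then
\begin{equation}\label{LaY}
N_{r+1}(fx)\le\tfrac12N_{r+1}(x)+CN(x).
\end{equation}
We claim that $N$ is essentially bounded.

Write $[x,x']=W^u_{loc}(x)\cap W^s_{loc}(x')$. By absolute continuity of the two foliations, $\sigma^u$ and $\sigma^s$ agree at $[x,x']$ for almost every pair of nearby points. By Fubini's theorem there are a countable dense set $\{x'_i\}$ and an $f$-invariant set $M'$ of full measure with the following properties. The section $\sigma^s$ is defined on the stable leaf of each $x'_i$. For $x\in M'$, the section $\sigma^u$ is defined on $W^u(x)$, and $\sigma^u=\sigma^s$ at $[x,x'_i]$ whenever $x$ and $x_i'$ are near each other.

Choose $R$ so that $E=\{x\in M':N(x)+N_{r+1}(x)\le R\}$ has positive measure. By ergodicity $\bigcup_{n\ge0}f^nE$ has full measure. Suppose that $N$ is unbounded on this union. For an integer $K>R$, take a forward orbit starting in $E$ on which $N$ exceeds $K$, and let $x_K$ be the first point where it does. By \eqref{LaY},
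\[
N_{r+1}(x_K)\le R+2CK\le(1+2C)N(x_K).
\]
So the sections $\sigma^u/N(x_K)$ on $W^u_\delta(x_K)$ have $C^r$ norm one and bounded $C^{r+1}$ norm. Local unstable leaves vary continuously in the $\Ci$ topology. Along a subsequence, $x_K\to x_\infty$ and these sections converge in $C^r$ to a section $\sigma_\infty$ on $W^u_\delta(x_\infty)$ of $C^r$ norm one.

Suppose $[x_\infty,x'_i]$ is interior to $W^u_\delta(x_\infty)$. At the points $[x_K,x'_i]$ we have $\sigma^u=\sigma^s$, and $\sigma^s$ is bounded on the local stable leaf of $x'_i$. Since $N(x_K)\to\infty$, the section $\sigma_\infty$ vanishes at $[x_\infty,x'_i]$. These points are dense in $W^u_\delta(x_\infty)$, so $\sigma_\infty=0$. This contradiction proves the claim.

Thus the derivatives of $\sigma^u$ of each order are essentially bounded. By symmetry, so are those of $\sigma^s$. Passing through $[x,x']$, we see that $\sigma$ satisfies a uniform Lipschitz bound for almost every pair $(x,x')$. Hence it has a continuous version. This version equals $\sigma^u$ on almost every unstable leaf and $\sigma^s$ on almost every stable leaf. These leaves are dense, so by the Arzel\`a--Ascoli theorem it is uniformly $\Ci$ along all leaves of both foliations. By Journ\'e's lemma \cite{J} it is $\Ci$.
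\end{proof}

\begin{corollary}\label{sections}
Under condition {\rm(3)}, every measurable $\Z^k$-invariant section of an equivariant bundle agrees almost everywhere with a $\Ci$ section. In particular, the Oseledets splitting of $f$ on any equivariant bundle agrees almost everywhere with a $\Ci$ invariant splitting.
\end{corollary}

\begin{proof}
Combine Propositions \ref{leafwise} and \ref{uniform}. The Oseledets spaces of $f$ in $V$ are preserved by the commuting maps, so the projections onto them are invariant sections of $\operatorname{End}V$.
\end{proof}

\begin{proof}[Proof of {\rm(3)$\Rightarrow$(1)} in Theorem \ref{main}]
By Corollary \ref{sections}, the Oseledets splitting $TM=\bigoplus E_i$ of $f$ is $\Ci$. In particular $E^s$ and $E^u$ are $\Ci$. Let $\chi_i\ne0$ be the exponent of $E_i$, and consider the equivariant sequence of jets
\[
0\to T^*M\otimes E_i\to J^1E_i\to E_i\to0 .
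\]
The exponents of the kernel are the numbers $\chi_i-\chi_j$, and none of them equals $\chi_i$. So the Oseledets space of $J^1E_i$ with exponent $\chi_i$ maps isomorphically onto $E_i$ almost everywhere. The inverse is a measurable invariant section of $\operatorname{Hom}(E_i,J^1E_i)$, hence is $\Ci$. It splits the sequence, so it is an invariant $\Ci$ connection on $E_i$. The direct sum of these is an $f$-invariant $\Ci$ connection on $TM$.

Benoist and Labourie \cite{BL} proved that a transitive Anosov diffeomorphism with $\Ci$ stable and unstable distributions which preserves a $\Ci$ connection is $\Ci$-conjugate to a hyperbolic automorphism of an infranilmanifold. This applies to $f$. By Section \ref{affine}, the conjugacy makes the whole action affine. It takes $\mu$ to Haar measure, so an algebraic rank one factor would contradict (3).
\end{proof}

\section{Affine actions and examples}\label{examples}

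\subsection{The converse}
Rates of mixing enter only here, to check that the affine models satisfy (2). Superpolynomial decay is enough.

\begin{proposition}\label{mixing}
Let $\mu$ be an invariant Gibbs measure and $g=\alpha(b)$. Suppose that for every $\beta>0$ there is $C_\beta$ such that for all Lipschitz $\varphi,\psi$ and all integers $j,m$,
\[
\Big|\int(\varphi\circ f^jg^m)\,\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|
\le\frac{C_\beta\,\|\varphi\|_{Lip}\|\psi\|_{Lip}}{(1+|j|+|m|)^{\beta}} .
\]
Then $\mu$ is a volume, it is the only invariant Gibbs measure, and it has no time-changed rank one factor.
\end{proposition}

\begin{proof}
The first two claims follow from the higher rank trick of \cite{KS94}. By smoothing, the decay estimate extends to H\"older functions. Let $\psi$ be H\"older with mean zero and with $\psi\circ g$ cohomologous to $\psi$. Coboundaries telescope, so
\[
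\sum_{j\in\Z}\int(\psi\circ f^j)\psi\,d\mu=\sum_{j\in\Z}\int(\psi\circ f^jg^m)\psi\,d\mu\longrightarrow0\qquad(m\to\infty).
\]
Thus $\psi$ has zero asymptotic variance and is a coboundary \cite[Proposition 4.12]{PP}. After subtracting means, this applies to $\log J$, to $\log J^u$, and to the potential of any invariant Gibbs measure. So all these functions are cohomologous to constants, and the two claims follow.

Now let $X,\tau,\Psi$ be as in Definition \ref{def}, except for the positivity of entropy. Put $W=(\Psi_{-n},\dots,\Psi_n)$. We show that $H(W)=o(n)$. We may assume that $\chi=\int\tau(a,\cdot)\,d\nu>0$. The limit of $\tau(ja,z)/j$ is $\Z^k$-invariant, so it equals $\chi$ almost everywhere. Let $R\ge1$ bound $|\tau(a,\cdot)|$ and $|\tau(b,\cdot)|$. Fix $\e>0$ and an integer $K>R/\chi$.

\emph{Step 1: $W$ is nearly determined by the position in $M$.}
Let $Q$ record $\tau(a,\cdot)$ and the $\Psi_i$ with $|i|\le R$. The $Q$-name over the times $|j|\le Kn$ determines $\tau(ja,z)$ for these $j$, and it determines $\Psi(z)_i$ for $i$ within $R$ of some $-\tau(ja,z)$. So it determines $W$ with high probability. Since $h_\nu(f)=h_\mu(f,P)$, the entropy of this $Q$-name given the $P$-name over the same times is $o(n)$.

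Let $\mathcal C$ be a partition of $M$ into cells, each contained in a ball of radius $r=e^{-\Lambda n}$ and containing a ball of radius $r/4$. If the constant $\Lambda$ is large, the images of a cell under $f^j$, $|j|\le Kn$, have diameters tending to zero. As $\mu(\partial P)=0$, the $P$-name has entropy $o(n)$ given $\mathcal C$. Altogether, $H(W\mid\mathcal C)=o(n)$.

For a cell $C$, let $\mathcal L(C)$ be the set of words $w$ with $\nu(W=w\mid C)\ge e^{-\e n}$. It has at most $e^{\e n}$ elements. Let $C(z)$ be the cell below $z$. By Markov's inequality, the set $B_n=\{z:W(z)\notin\mathcal L(C(z))\}$ has measure tending to zero.

\emph{Step 2: $W$ is seen again at a distant time.}
Put $m=\lfloor e^{\e n}\rfloor$. We claim that with high probability there is $t=mb+ja$ with
\begin{equation}\label{return}
|j|\le Km,\qquad|\tau(t,z)|\le R,\qquad tz\notin B_n .
\end{equation}
The first two conditions can be met with high probability. Indeed, $|\tau(mb,z)|\le Rm$, while $\tau(ja,g^mz)$ has steps at most $R$ and slope $\chi>R/K$.

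For the third, let $\Z^k$ act on $X\times\Z$ by $t(z,i)=(tz,i+\tau(t,z))$. Almost every $f$-orbit runs from $-\infty$ to $+\infty$ and meets $X\times[-R,R]$. So the space of $f$-orbits inherits a finite measure, and $g$ preserves it. The set of orbits meeting $B_n\times[-R,R]$ has measure at most $(2R+1)\nu(B_n)\to0$. The law of the orbit of $(z,0)$ is absolutely continuous with respect to this measure. Hence with high probability the orbit of $g^m(z,0)$ avoids $B_n\times[-R,R]$. This proves the claim.

Let $\mathcal L'(C)$ consist of the words which, after a shift by at most $R$, agree on the overlap with a word of $\mathcal L(C)$. It has at most $ce^{\e n}$ elements, where $c$ depends only on $R$. If \eqref{return} holds and $z\notin B_n$, then
\begin{equation}\label{both}
W(z)\in\mathcal L(C(z))\cap\mathcal L'(C(tz)).
\end{equation}

\emph{Step 3: counting.}
Majorize the indicators of cells by functions with Lipschitz norm $O(1/r)$ supported in balls of radius $2r$. Taking $\beta$ large gives a constant $c'$ such that, for large $n$,
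\[
\mu(C\cap\alpha(t)^{-1}C')\le c'\mu(C)\mu(C')
\]
for all cells $C,C'$ and all $t=mb+ja$.

Let $p(w)$ be the total measure of the cells $C'$ with $w\in\mathcal L'(C')$. Then $\sum_wp(w)\le ce^{\e n}$, so at most $ce^{4\e n}$ words have $p(w)\ge e^{-3\e n}$. Consider the set of $z$ for which $p(W(z))<e^{-3\e n}$ and \eqref{both} holds for some $|j|\le Km$. Summing over $j$, over $C$, over $w\in\mathcal L(C)$ and over $C'$, we bound its measure by
\[
(2Km+1)\,c'\,e^{\e n}e^{-3\e n}\longrightarrow0 .
\]
So with high probability $W$ is one of at most $ce^{4\e n}$ words, and $H(W)\le4\e n+o(n)$. Since $\e$ is arbitrary, $H(W)=o(n)$.
\end{proof}

\begin{proof}[Proof of {\rm(1)$\Rightarrow$(2)} in Theorem \ref{main}]
Invariant Gibbs measures and time-changed rank one factors for $a$ remain such for positive multiples of $a$. By Section \ref{affine}, Haar measure satisfies the hypothesis of Proposition \ref{mixing} for such a multiple.
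\end{proof}

\begin{proof}[Proof of Corollaries \ref{iso} and \ref{nil}]
In Corollary \ref{iso}, the action $\rho$ satisfies (3). Definition \ref{def} is invariant under measurable isomorphism, so $\alpha$ satisfies (3).

In Corollary \ref{nil}, the linearization satisfies (2). The Franks--Manning conjugacy is bi-H\"older, so it matches the invariant Gibbs measures, and $\alpha$ satisfies (2). Thus $\alpha$ is smoothly conjugate to an affine action. That action is affinely conjugate to the linearization by Section \ref{affine}. Finally, the exponents of an algebraic rank one factor are proportional and take both signs, so a TNS action has no such factor.
\end{proof}

\subsection{The role of the time change}
The following construction adapts Vinhage's time change \cite{V} so that it has a global cross-section with constant return times.

\begin{proof}[Proof of Proposition \ref{obstruction}]
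Let $F$ be the diffeomorphism and $c$ the invariant class, which we may take to be primitive. Let $\Sigma$ be the mapping torus, $F^s$ the suspension flow, and $\vartheta:\Sigma\to\R/\Z$ the projection. Since $c$ is invariant, it is the restriction of the class of a smooth map $\theta:\Sigma\to\R/\Z$. Let $\varphi$ be the derivative of $\theta$ along the flow.

The averages of $\varphi$ over periodic orbits are not all equal. Otherwise, by the Liv\v sic theorem, subtracting a continuous real function from $\theta$ would turn $e^{2\pi i\theta}|_{M_0}$ into an eigenfunction of $F$. As $F$ is topologically mixing, this function would be constant, contradicting $c\neq0$.

Fix an integer $n\ge3\max|\varphi|$. Define $p:\Sigma\times\Sigma\to\R^2/\Z^2$ by
\[
p(y_1,y_2)=\big(n\vartheta(y_1)+\theta(y_2),\ \theta(y_1)+n\vartheta(y_2)\big),
\]
and put $M=p^{-1}(0)$. For $t\in\Z^2$ and $(y_1,y_2)\in M$, the equations
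\[
ns_1+\int_0^{s_2}\varphi(F^sy_2)\,ds=t_1,\qquad
\int_0^{s_1}\varphi(F^sy_1)\,ds+ns_2=t_2
\]
have a unique solution, which satisfies $|(s_1,s_2)-t/n|_\infty\le|t|_\infty/2n$. Put $\alpha(t)(y_1,y_2)=(F^{s_1}y_1,F^{s_2}y_2)$. This is a smooth action on the compact manifold $M$, which is transverse to the orbits of the product $\R^2$ action. Its derivative is induced by the derivative of the product action modulo the orbit directions. For $t=(j,j)$ with $j>0$ both $s_i$ are at least $j/2n$, so $\alpha(1,1)$ is Anosov.

Let $\hat\Sigma$ be the $\Z^2$-cover of $\Sigma\times\Sigma$ defined by $p$. It is connected, because loops in the two copies of $M_0$ give the classes $(0,1)$ and $(1,0)$. The lifted product action identifies $\hat\Sigma$ with $M\times\R^2$. So $M$ is connected, and it is the orbit space of the lifted action. The deck group induces $\alpha$ on it, up to sign. Products of periodic orbits give a dense set of finite $\alpha$-orbits. Hence $\alpha(1,1)$ and all its powers are transitive.

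Let $h$ be a continuous function on $M$ invariant under some $t\ne0$. By symmetry assume $|t_1|\ge|t_2|$. Extend $h$ to a function $\hat h$ on $\hat\Sigma$ that is constant on the lifted orbits. It is invariant under the deck transformation $t$. Along the multiples $jt$, the time $s_1$ tends to $+\infty$ in one direction and to $-\infty$ in the other. Uniform continuity near $M$ then shows that $\hat h$ is constant on the lifted strong stable and strong unstable leaves of the first factor. It is also constant along the flow, so it is locally constant in $y_1$.

Therefore $\hat h$ is invariant under the deck transformations given by loops in the first factor. These include $(0,1)$ and an element with first coordinate $n$, so they form a subgroup of finite index. Thus $h$ is invariant under a power of $\alpha(1,1)$, and it is constant. A rank one factor is fixed pointwise by some $t\ne0$, so $\alpha$ has no continuous one.

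Finally, take a point of $M$ on a product of two periodic orbits, on which $\varphi$ has averages $\bar\varphi_1$ and $\bar\varphi_2$. The Lyapunov hyperplanes at this point are the lines spanned by $(\bar\varphi_2,n)$ and $(n,\bar\varphi_1)$. They depend on the point. For an affine action they do not, so $\alpha$ is not smoothly conjugate to one.
\end{proof}

\begin{thebibliography}{DSVX}

\bibitem[BL]{BL} Y. Benoist, F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993), 285--308.

\bibitem[B]{B} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage, D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem[DX]{DX} D. Damjanovi\'c, D. Xu, \emph{On classification of higher rank Anosov actions on compact manifold}, Israel J. Math. 238 (2020).

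\bibitem[FKS1]{FKS1} D. Fisher, B. Kalinin, R. Spatzier, \emph{Totally non-symplectic Anosov actions on tori and nilmanifolds}, Geom. Topol. 15 (2011), 191--216.

\bibitem[FKS2]{FKS2} D. Fisher, B. Kalinin, R. Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, with an appendix by J. F. Davis, J. Amer. Math. Soc. 26 (2013), 167--198.

\bibitem[Fr]{Fr} J. Franks, \emph{Anosov diffeomorphisms on tori}, Trans. Amer. Math. Soc. 145 (1969), 117--124.

\bibitem[GS]{GS} A. Gorodnik, R. Spatzier, \emph{Mixing properties of commuting nilmanifold automorphisms}, Acta Math. 215 (2015), 127--159.

\bibitem[H]{H} M. Hirsch, \emph{Anosov maps, polycyclic groups and homology}, Topology 10 (1971), 177--183.

\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[KKRH]{KKRH} B. Kalinin, A. Katok, F. Rodriguez Hertz, \emph{Nonuniform measure rigidity}, Ann. of Math. 174 (2011), 361--400.

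\bibitem[KaSa1]{KaSa1} B. Kalinin, V. Sadovskaya, \emph{Global rigidity for totally nonsymplectic Anosov $\Z^k$ actions}, Geom. Topol. 10 (2006), 929--954.

\bibitem[KaSa2]{KaSa2} B. Kalinin, V. Sadovskaya, \emph{On the classification of resonance-free Anosov $\Z^k$ actions}, Michigan Math. J. 55 (2007), 651--670.

\bibitem[KaSa3]{KaSa3} B. Kalinin, V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017), 341--368; arXiv:1604.03963.

\bibitem[KaSp]{KaSp} B. Kalinin, R. Spatzier, \emph{On the classification of Cartan actions}, Geom. Funct. Anal. 17 (2007), 468--490.

\bibitem[KS94]{KS94} A. Katok, R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994), 131--156.

\bibitem[KS96]{KS96} A. Katok, R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996), 751--778.

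\bibitem[KS97]{KS97} A. Katok, R. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. 216 (1997), 287--314.

\bibitem[L]{L} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms, II}, Ann. of Math. 122 (1985), 540--574.

\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. 123 (1986), 537--611.

\bibitem[MS]{MS} A. Maldonado, M. Son, \emph{Rigidity phenomena for time changes of products of Anosov flows}, arXiv:2606.04521.

\bibitem[M]{M} A. Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974), 422--429.

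\bibitem[Me]{Me} K. Melnick, \emph{Non-stationary smooth geometric structures for contracting measurable cocycles}, Ergodic Theory Dynam. Systems 39 (2019), 392--424.

\bibitem[PP]{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem[RH]{RH} F. Rodriguez Hertz, \emph{Global rigidity of certain abelian actions by toral automorphisms}, J. Mod. Dyn. 1 (2007), 425--442.

\bibitem[RHW]{RHW} F. Rodriguez Hertz, Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014), 165--209.

\bibitem[Sp]{Sp} R. Spatzier, \emph{On the work of Zhiren Wang on rigidity in dynamics}, arXiv:2512.24444.

\bibitem[SV]{SV} R. Spatzier, K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024).

\bibitem[St]{St} A. Starkov, \emph{The first cohomology group, mixing, and minimal sets of the commutative group of algebraic actions on a torus}, J. Math. Sci. 95 (1999), 2576--2582.

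\bibitem[V]{V} K. Vinhage, \emph{Instability for rank one factors of product actions}, arXiv:2203.14480.

\bibitem[W]{W} P. Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds}, Math. Systems Theory 4 (1970), 327--333.

\end{thebibliography}

\end{document}
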